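\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sol}{\mathscr{S}}
\newcommand{\NT}{\widetilde{\mathcal{N}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
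\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\avg}{avg}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[An elliptic measure for elliptic systems]{An elliptic measure for elliptic systems.\\[0.3cm]
{\small Weighted norm inequalities for the Dirichlet problem with complex coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study divergence form elliptic systems in the upper half-space whose bounded complex coefficients are independent of the transversal variable or satisfy the Dahlberg--Kenig--Pipher condition. No symmetry, block structure or smallness is assumed. We prove that, after a single change of density depending only on the system, the Dirichlet problem is well posed in $L^p$ for every $1<p\le\infty$. In fact, the normalized solutions are dominated pointwise by the maximal function of their data with respect to an $A_1$ weight, which plays the role of the elliptic measure. It follows that unweighted $L^p$ estimates and the weak maximum principle always hold on big pieces of the boundary. The main step is a corona decomposition in which all solutions vanishing on the boundary satisfy uniform Lipschitz estimates.
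\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The solution of the Kato problem \cite{AHLMT} led to an $L^p$ theory \cite{Auscher}, and then to a weighted theory \cite{AM}, for divergence form operators $L$ on $\R^n$ with bounded complex coefficients. Within this program, Martell and Prisuelos-Arribas \cite{MP} proved weighted norm inequalities for the conical square functions of the heat and Poisson semigroups. Their exponents and weights are limited by the critical numbers of $L$. The Poisson extension $u(x,t)=e^{-t\sqrt L}f(x)$ solves the Dirichlet problem for $-\partial_t^2+L$. Their estimates for it thus belong to the block case of a larger question, which has motivated much of the subject: \emph{in which Lebesgue spaces can one solve the Dirichlet problem for a general elliptic operator with $t$-independent coefficients?}

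For real equations the answer comes from the elliptic measure $\omega$. The non-tangential maximal function of a solution is dominated by the maximal function of its data with respect to $\omega$ \cite{CFMS}, so the problem is solvable in $L^p(\omega)$ for $1<p\le\infty$. Moreover, $\omega$ is given by an $A_\infty$ weight. This is due to Jerison and Kenig \cite{JK} for symmetric coefficients, to Kenig, Koch, Pipher and Toro \cite{KKPT} in the plane, and to Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP1} in general. Kenig and Pipher \cite{KP} obtained the same conclusion under a Carleson measure condition on the gradient of the coefficients.

Complex equations and systems have no maximum principle, and the solvability results known to us need further assumptions. In the $t$-independent case they cover Hermitian, block and constant matrices, real equations, and small perturbations of these; see \cite{AAM, AE, HKMP2}. Under Carleson measure conditions they require smallness or a special structure \cite{DHM, DP}. Some restriction is unavoidable as long as the underlying measure is Lebesgue measure. The real examples in \cite{KKPT} exclude all exponents below any given one, the complex examples in \cite{May} exclude large exponents, and a diagonal system may contain an equation of each kind.

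In this paper we let the system choose the weight, and we show that the restrictions then disappear. Every $t$-independent system has a positive measure which controls its Dirichlet problem as the elliptic measure does for a real equation.

Let us describe the setting. Fix $n,N\ge1$ and let $\V=\C^{N\times(n+1)}$, with Hermitian product $\langle\cdot,\cdot\rangle$. Let $A$ be a measurable function on $\R^{n+1}_+=\{(x,t):x\in\R^n,\ t>0\}$, with values in the linear maps of $\V$, such that
\begin{equation}\label{ellip}
\Re\langle A\xi,\xi\rangle\ge\lambda|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|,\qquad \xi\in\V,
\end{equation}
almost everywhere, for some $0<\lambda\le\Lambda<\infty$. A \emph{solution} is a $\C^N$-valued function $u\in W^{1,2}_{\rm loc}$ satisfying $\dv(A\nabla u)=0$ weakly. We assume one of the following:
\begin{enumerate}
\item[(I)] $A(x,t)=A(x)$ does not depend on $t$;
\item[(II)] $A\in W^{1,2}_{\rm loc}$ and $t|\nabla A|^2\,dx\,dt$ is a Carleson measure.
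\end{enumerate}
Unless otherwise indicated, constants depend only on $n,N,\lambda,\Lambda$ and, in case (II), on the Carleson norm, which may be arbitrarily large.

Since solutions need not be locally bounded, we average over the Whitney regions $W(x,t)=\{(y,s):|y-x|<2\sqrt n\,t,\ t/4<s<2t\}$ and set
$$
\NT u(x)=\sup_{t>0}\Big(\fint_{W(x,t)}|u|^2\Big)^{\frac12}.
$$
We say that $u$ has \emph{boundary value} $f$ if $\fint_{W(x,t)}|u-f(x)|^2\to0$ as $t\to0$, for a.e.~$x$. Balls in $\R^n$ are written $\Delta(x,r)$. A weight $w$ is in $A_1$ if $\fint_\Delta w\le C\operatorname*{ess\,inf}_\Delta w$ for all balls $\Delta$. The measure $d\omega=w\,dx$ is then doubling, and $\M_\omega$ denotes its Hardy--Littlewood maximal operator. Given $\gamma>0$, we use the Poisson type kernel
\begin{equation}\label{kernel}
\K_t(x,y)=\Big(\frac{t}{t+|x-y|}\Big)^{\gamma}\frac1{\omega(\Delta(x,t+|x-y|))}.
\end{equation}

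\begin{theorem}\label{thm:main}
Let $A$ satisfy \eqref{ellip} and either {\rm(I)} or {\rm(II)}. There exist $\gamma>0$, a measure $d\omega=w\,dx$ with $w\in A_1$, and a smooth function $H>0$ on $\R^{n+1}_+$ such that
\begin{equation}\label{H-carl}
t|\nabla\log H|\le C,\qquad |\nabla\log H|\,dx\,dt\ \text{ is a Carleson measure of norm at most }C.
\end{equation}
The function $H$ has a boundary value $h$ with $\log h\in\mathrm{BMO}(\R^n)$, and the following hold.
\begin{enumerate}
\item[$(a)$] For every measurable $f$ with $\M_\omega(f/h)\not\equiv\infty$ there is a solution $u_f$, linear in $f$ and with boundary value $f$, such that
\begin{equation}\label{main-est}
\Big(\fint_{W(x,t)}\Big|\frac{u_f}{H}\Big|^2\Big)^{\frac12}
\le C\int_{\R^n}\K_t(x,y)\,\frac{|f(y)|}{h(y)}\,d\omega(y),\qquad (x,t)\in\R^{n+1}_+.
\end{equation}
In particular, $\NT(u_f/H)\le C\M_\omega(f/h)$ everywhere.
\item[$(b)$] If $u$ is a solution with boundary value $0$ and $\M_\omega(\NT(u/H))\not\equiv\infty$, then $u=0$.
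\item[$(c)$] If $g\in C_c^\infty(\R^n;\C^N)$, then $u_{hg}$ is the limit in $W^{1,2}_{\rm loc}$, as $j\to\infty$, of the Lax--Milgram solutions with data $H(\cdot,2^{-j})g$.
\end{enumerate}
\end{theorem}

Part $(c)$ shows that these solutions come from the usual variational problem. Parts $(a)$ and $(b)$, together with Muckenhoupt's theorem for the doubling measure $\omega$, immediately give well-posedness.

\begin{corollary}\label{cor:Lp}
Let $1<p\le\infty$ and $f/h\in L^p(\omega)$. There is exactly one solution $u$ with boundary value $f$ and $\NT(u/H)\in L^p(\omega)$, and
$$
\|\NT(u/H)\|_{L^p(\omega)}\le C_p\|f/h\|_{L^p(\omega)}.
$$
For $1<p<\infty$ the same is true in $L^p(v\,d\omega)$ for every $v\in A_p(\omega)$, with a constant depending also on $v$. For $p=1$ the weak type estimate holds for $u_f$.
\end{corollary}

The case $p=\infty$ is a maximum principle: if $|f|\le h$, then $|u|\le CH$ in Whitney averages. Since $\log H$ varies slowly, the theorem also has a consequence in which no weight appears.

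\begin{corollary}\label{cor:big}
For every $0<\eta<1$ and every dyadic cube $P\subset\R^n$ there is a set $E\subset P$, with $|E|\ge(1-\eta)|P|$, such that for every $f\in L^1(\R^n)$ vanishing off $E$,
$$
\sup_{t\le\ell(P)}\Big(\fint_{W(x,t)}|u_f|^2\Big)^{\frac12}\le C_\eta\,\M f(x),\qquad x\in E.
$$
Here $\M$ is the usual maximal operator. Thus the unweighted $L^p$ estimate holds on $E$ for all $1<p\le\infty$.
\end{corollary}

Flattening a Lipschitz graph preserves (I), so these results apply above any Lipschitz graph. They seem to be new even for the Lam\'e system in dimension four and higher. In dimension three its unweighted weak maximum principle is due to Dahlberg and Kenig \cite{DK}.

The proof of Theorem \ref{thm:main} has three steps. First, we show that the error made in replacing the system by a homogenized one satisfies a square Carleson condition (Proposition \ref{prop:CH}). Second, we deduce a Lipschitz estimate for solutions vanishing on the boundary, valid across any range of scales that avoids a fixed Carleson family of cubes (Theorem \ref{thm:corona}). Third, we cross the exceptional cubes using only the energy. This may cost almost half a derivative for the system and almost half a derivative for its adjoint. The function $H$ compensates for both losses, and the margin given by Meyers' inequality makes $w$ an $A_1$ weight.

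Several of our tools are borrowed. The variational principle in the first step is that of Cherkaev and Gibiansky \cite{CG}, in the subadditive form of \cite{ArM, AKM}. We combine it with the multiscale Poincar\'e inequality of \cite{AKM} and the oscillating test functions of \cite{MT}. The iteration in the second step follows the scheme of \cite{AL, GNO}, and corona decompositions are as in \cite{DS}. The closest earlier works on these two steps concern real equations. David, Li and Mayboroda \cite{DLM} proved, under a condition like (II), that positive solutions vanishing on the boundary are close to linear functions in a Carleson sense. David, Gloria, Mayboroda and Qi \cite{DGMQ} used homogenization in place of (II) for locally periodic coefficients. Lemma \ref{lem:envelope} is related to the compactness argument of \cite{CGO}, and weights that absorb the singularities of positive semigroups appear in \cite{MS}.

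Section \ref{sec:local} contains notation and two estimates valid for all elliptic systems. The three steps above occupy Sections \ref{sec:CH}, \ref{sec:corona} and \ref{sec:weights}. Theorem \ref{thm:main} and Corollary \ref{cor:big} are proved in Section \ref{sec:proofs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local estimates}\label{sec:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\D$ be the dyadic cubes of $\R^n$. A cube $Q$ has center $x_Q$ and side $\ell(Q)$. We write $\D_j(Q)$ for its dyadic subcubes of side $2^{-j}\ell(Q)$, and $W_Q=Q\times(\ell(Q)/2,\ell(Q)]$. A family $\B\subset\D$ is \emph{Carleson} if $\sum_{Q\in\B,\,Q\subset P}|Q|\le C|P|$ for all $P\in\D$.

Set $m=n+2$ and fix a real orthonormal basis of compactly supported wavelets of class $C^{m+2}$ coming from a multiresolution analysis \cite{Dau}. Let $\Pi_k$ be the projection onto the span of the wavelets of scale larger than $2^{-k}$. Its kernel vanishes for $|x-y|>C2^{-k}$, has integral $1$ in $y$, and satisfies $|\nabla_y^j\Pi_k(x,y)|\le C2^{k(n+j)}$ for $j\le m+2$. Also,
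\begin{equation}\label{wavelet}
\Pi_{k+1}(x,y)-\Pi_k(x,y)=\sum_{\psi\text{ of scale }2^{-k}}\psi(x)\psi(y).
\end{equation}
Fix a large dimensional constant $\kappa\ge16\sqrt n$. A real function $\phi$ is \emph{adapted} to $Q$ if it is supported in $\Delta(x_Q,\kappa\ell(Q)/2)$ and $|\nabla^j\phi|\le C\ell(Q)^{-n-j}$ for $j\le m+2$. We choose $\kappa$ so that, when $\ell(Q)=2^{-k}$, the following are adapted to $Q$: the functions $\Pi_k(x,\cdot)$ with $x\in Q$, and the functions $|Q|^{-1/2}\psi$ with $\psi$ a wavelet of scale $2^{-k}$ whose support meets $Q$.

All balls $B\subset\R^{n+1}$ will be centered on $\{t=0\}$, and $B^+=B\cap\R^{n+1}_+$. Let $B_Q$ be the ball with center $(x_Q,0)$ and radius $\kappa\ell(Q)$. Then $W_Q\subset B_Q\subset B_P$ whenever $Q\subset P$.

We denote by $\Sol(B)$ the space of solutions $v\in W^{1,2}(B^+)$ with zero trace on $\{t=0\}$. Functions on $B^+$ are extended by zero to $B$. If $B$ has radius $r$, put $\|\phi\|_{C^j(B)}=\sum_{i\le j}r^i\|\nabla^i\phi\|_\infty$ and
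$$
\|v\|_B=\Big(\fint_B|\nabla v|^2\Big)^{\frac12},\qquad
[v]_B=\sup\Big\{\frac1r\Big|\fint_B\langle v,\phi\rangle\Big|:\phi\in C^m_c(B),\ \|\phi\|_{C^m(B)}\le1\Big\}.
$$
We abbreviate $\|v\|_Q=\|v\|_{B_Q}$. By Poincar\'e's inequality, $\Sol(B)$ is a Hilbert space with norm $\|\cdot\|_B$, and $[v]_B\le C\|v\|_B$ on it.

We use three classical facts \cite{Gi, GM}. The first is Caccioppoli's inequality, in the interior and at the flat boundary. The second is Meyers' inequality: there is $q>2$ such that $(\fint_{\frac12B}|\nabla v|^q)^{1/q}\le C\|v\|_B$ for $v\in\Sol(B)$. The third is $W^{j,2}$ regularity, for all $j$ and up to a flat boundary with zero data, for constant coefficient systems satisfying \eqref{ellip}.

\begin{lemma}\label{lem:weak}
If $v\in\Sol(B)$, then $\|v\|_{\frac12B}\le C[v]_B$.
\end{lemma}

\begin{proof}
Let $B$ have radius $1$. Take $\frac12\le s<s'\le1$, $s''=(s+s')/2$ and $0<\epsilon<(s'-s)/2$. Comparing $v$ with its mollification at scale $\epsilon$ gives
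$$
\|v\|_{L^2(s''B)}\le\epsilon\|\nabla v\|_{L^2(s'B)}+C\epsilon^{-n-1-m}[v]_B.
$$
Take $\epsilon$ to be a small multiple of $s'-s$. By Caccioppoli's inequality,
$$
\|\nabla v\|_{L^2(sB)}\le\tfrac12\|\nabla v\|_{L^2(s'B)}+C(s'-s)^{-n-2-m}[v]_B.
$$
The usual iteration over radii \cite[Chapter V, Lemma 3.1]{Gi} removes the first term.
\end{proof}

For dyadic cubes $Q\subset P$ we define the growth factor
$$
\rho(Q,P)=\sup\{\|v\|_Q:\ v\in\Sol(B_P),\ \|v\|_P\le1\},
$$
and we write $\rho^*(Q,P)$ for the same quantity for $A^*$. Clearly,
\begin{equation}\label{submult}
\rho(Q,P)\le\rho(Q,R)\,\rho(R,P)\quad\text{if }Q\subset R\subset P,\qquad
\rho(Q,P)\le\Big(\frac{\ell(P)}{\ell(Q)}\Big)^{\frac{n+1}2}.
\end{equation}
In the next estimate the supremum over solutions is inside the sum.

\begin{lemma}\label{lem:envelope}
There is $0<\sigma<\frac12$ such that, for all $P\in\D$ and $j\ge0$,
$$
\sum_{Q\in\D_j(P)}\rho(Q,P)^2|Q|\le C\,2^{j(1-2\sigma)}|P|.
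$$
\end{lemma}

\begin{proof}
Let $B=B_P$, rescaled to have radius $1$. For $\frac12\le s<s'\le1$, the inclusion of $\Sol(s'B)$ into $L^2(s'B)$ has singular values $O(i^{-1/(n+1)})$, as does that of $W^{1,2}(s'B)$. By Caccioppoli's inequality, the restriction $\Sol(s'B)\to\Sol(sB)$ factors through this inclusion. It therefore belongs to the Schatten class of exponent $n+2$. Composing $n+2$ such maps, we see that the restriction $\Sol(B)\to\Sol(\frac12B)$ has bounded Hilbert--Schmidt norm. That is, $\sum_i\|v_i\|_{\frac12B}^2\le C$ for an orthonormal basis $\{v_i\}$ of $\Sol(B)$.

By \eqref{submult} we may assume $j\ge5$. The balls $B_Q$, $Q\in\D_j(P)$, then have bounded overlap and lie in $\frac14B\cap\{|t|<2^{-j}\}$. Also $\rho(Q,P)^2\le\sum_i\|v_i\|_Q^2$. By the inequalities of H\"older and Meyers, with $2\sigma=1-2/q$,
$$
\frac1{|P|}\sum_{Q\in\D_j(P)}\rho(Q,P)^2|Q|
\le C2^j\sum_i\int_{\frac14B\cap\{t<2^{-j}\}}|\nabla v_i|^2
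\le C2^{j(1-2\sigma)}\sum_i\|v_i\|^2_{\frac12B}.\qedhere
$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Carleson measure condition for the homogenization error}\label{sec:CH}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Hypotheses (I) and (II) will be used only through the following property.

\begin{definition}\label{def:CH}
We say that $A$ satisfies (CH) if there are $M\ge1$, numbers $\eps_Q\ge0$, and constant matrices $A_Q$ satisfying \eqref{ellip} with constants $M^{-1}$ and $M$, such that
\begin{equation}\label{CH1}
\sum_{Q\subset P}\eps_Q^2|Q|\le M|P|,\qquad P\in\D,
\end{equation}
and
\begin{equation}\label{CH2}
\frac1{|B_Q|}\Big|\int_{B_Q^+}\langle(A-A_Q)\nabla v,\Phi\rangle\Big|\le\eps_Q\|v\|_Q\|\Phi\|_{C^2(B_Q)}
\end{equation}
for all $Q\in\D$, all $v\in\Sol(B_Q)$, and all $\Phi\in C^2(\overline{B_Q^+};\V)$ vanishing near $\partial B_Q$.
\end{definition}

Note that $\Phi$ need not vanish on $\{t=0\}$.

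\begin{proposition}\label{prop:CH}
Under {\rm(I)} or {\rm(II)}, both $A$ and $A^*$ satisfy {\rm(CH)}.
\end{proposition}

For case (I) we need correctors. In the next lemma, $\mathbb E_j$ denotes averaging over the cubes of $\D_j(Q)$.

\begin{lemma}\label{lem:corr}
Let $A=A(x)$, and let $\D'$ be any dyadic grid in $\R^n$. For each $Q\in\D'$ there are a number $\delta_Q\ge0$, a constant matrix $\bar A$ with $|\bar A|\le C$, and a linear map $\xi\mapsto\chi_\xi$ from $\V$ to $W^{1,2}(Q;\C^N)$, with the following properties. First, $\sum_{Q\subset P}\delta_Q^2|Q|\le C|P|$ for all $P\in\D'$. Second, if $|\xi|=1$ and $\Gamma=\xi+(\nabla_x\chi_\xi,0)$, then $\fint_Q|\Gamma|^2\le C$, the field $A\Gamma$ is divergence free in $Q\times\R$, and
\begin{equation}\label{corr}
\Big(\fint_Q|\mathbb E_j\Xi|^2\Big)^{\frac12}\le C2^{j/4}\delta_Q\quad\text{for }j\ge0,\qquad\text{where }\ \Xi=(A\Gamma-\bar A\xi,\ \Gamma-\xi).
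\end{equation}
\end{lemma}

\begin{proof}
Write $A=S+T$, with $S^*=S\ge\lambda$ and $T^*=-T$. For $X=(E,J)\in\V^2$ put
$$
Y=S^{-1}(J-TE),\qquad \mathbf AX=(SE+TY,\ Y),\qquad \mathbf RX=(J,E).
$$
Then $\langle\mathbf AX,X'\rangle=\langle SE,E'\rangle+\langle SY,Y'\rangle$. Hence $\mathbf A$ is Hermitian and $C^{-1}\le\mathbf A\le C$. Since $J=SY+TE$,
\begin{equation}\label{double}
(\mathbf A+\mathbf R)X=(A\Gamma,\Gamma),\qquad\text{where }\Gamma=E+Y.
\end{equation}

Consider the closed subspaces of $L^2(Q;\V)$
$$
\mathcal G_Q=\{(\nabla_x\phi,c):\phi\in W^{1,2}(Q;\C^N),\ c\in\C^N\},\qquad
\mathcal U_Q=\{(\nabla_x\phi,0):\phi\in W^{1,2}_0(Q;\C^N)\}.
$$
All elements of $\mathcal V_Q=\mathcal U_Q\times\mathcal G_Q^\perp$ have mean zero. For $z\in\V^2$, let $X_Q$ be the minimizer of $\fint_Q\langle\mathbf AX,X\rangle$ over $z+\mathcal V_Q$. It is linear in $z$, and $\mathbf AX_Q\perp\mathcal V_Q$. The minimum equals $\langle\mathbf a_Qz,z\rangle$ for a Hermitian matrix with $C^{-1}\le\mathbf a_Q\le C$; the lower bound is Jensen's inequality. Polarization and the orthogonality give $\fint_Q\mathbf AX_Q=\mathbf a_Qz$.

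Write $X_Q=(E,J)$. The orthogonality says that $Y\in\mathcal G_Q$ and $SE+TY\perp\mathcal U_Q$. Also $E\in\mathcal G_Q$ and $J\perp\mathcal U_Q$. By \eqref{double}, $\Gamma\in\mathcal G_Q$ and $A\Gamma\perp\mathcal U_Q$. The latter means that the $t$-independent field $A\Gamma$ is divergence free.

Given $\xi$, take $z=(0,(\mathbf a_Q)_{22}^{-1}\xi)$, where $(\mathbf a_Q)_{22}$ is the lower right block. Then $|z|\le C|\xi|$ and $\fint_Q\Gamma=\xi$. Thus $\Gamma=\xi+(\nabla_x\chi_\xi,0)$ for a unique $\chi_\xi$ of mean zero. We define $\bar A\xi=\fint_QA\Gamma$, so that $\mathbb E_0\Xi=0$.

Fix $j\ge1$ and let $\avg$ denote the average over $Q'\in\D_j(Q)$. Keep $z$ fixed, and let $\widetilde X$ equal $X_{Q'}$ on each $Q'$. Then $\widetilde X\in z+\mathcal V_Q$. Setting $\mathbf b=\avg\mathbf a_{Q'}-\mathbf a_Q$, we get
\begin{equation}\label{defect}
\fint_Q\langle\mathbf A(\widetilde X-X_Q),\widetilde X-X_Q\rangle=\langle\mathbf bz,z\rangle.
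\end{equation}
This holds for every $z\in\V^2$, so $\mathbf b\ge0$. Let $\mu(Q)=\tr\mathbf a_Q+\tr\mathbf a_Q^2$. Then
$$
d_j(Q):=\avg\mu(Q')-\mu(Q)=\tr\mathbf b+2\tr(\mathbf a_Q\mathbf b)+\avg\tr\big((\mathbf a_{Q'}-\mathbf a_Q)^2\big),
$$
and the three terms are non-negative. By \eqref{double},
$$
\fint_{Q'}\Xi=\fint_{Q'}(\mathbf A+\mathbf R)(X_Q-\widetilde X)+(\mathbf a_{Q'}-\mathbf a_Q)z.
$$
Together with \eqref{defect}, this gives $\fint_Q|\mathbb E_j\Xi|^2\le Cd_j(Q)$. Since $0\le\mu\le C$, summing by generations and telescoping gives $\sum_{Q\subset P}d_j(Q)|Q|\le Cj|P|$. It remains to take $\delta_Q^2=\sum_{j\ge1}2^{-j/2}d_j(Q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CH}]
Both hypotheses are preserved by taking adjoints, so it suffices to treat $A$.

In case (II), let $A_Q$ be the mean of $A$ on $B_Q^+$. By the Cauchy--Schwarz inequality and the Poincar\'e inequality with the distance to the boundary as a weight \cite{BS}, \eqref{CH2} holds with $\eps_Q^2=C\fint_{B_Q^+}t^2|\nabla A|^2$. Since $\sum_Q\ell(Q)^{-1}\mathbf 1_{B_Q^+}\le C/t$, \eqref{CH1} follows from (II).

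Assume (I). There are $3^n$ dyadic grids such that every ball of $\R^n$ lies in a cube of comparable size from one of them. Given $Q\in\D$, choose such a cube $Q^\sharp\supset\Delta(x_Q,2\kappa\ell(Q))$. Apply Lemma \ref{lem:corr} to $A^*$ on $Q^\sharp$, and let $\delta=\delta_{Q^\sharp}$. The map $Q\mapsto Q^\sharp$ has bounded multiplicity, so the numbers $\eps_Q=C\delta$ satisfy a bound of the form \eqref{CH1}. If $\delta$ exceeds a small fixed constant, \eqref{CH2} is trivial with $A_Q=\lambda I$. We may therefore assume that $\delta$ is small, and we take $A_Q=\bar A^*$.

Rescale so that $B=B_Q$ has radius $1$, and fix $|\xi|=1$. For $\phi\in W^{1,2}(Q^\sharp;\V^2)$ and $i\ge0$,
$$
\int\langle\Xi,\phi\rangle=\int\langle\mathbb E_i\Xi,\phi\rangle+\sum_{j>i}\int\langle\mathbb E_j\Xi,(\mathbb E_j-\mathbb E_{j-1})\phi\rangle.
$$
Take $2^{-i}\approx t$. By \eqref{corr} and Poincar\'e's inequality,
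\begin{equation}\label{msp}
\Big|\int_{Q^\sharp}\langle\Xi,\phi\rangle\Big|\le C\delta\,t^{-1/4}\big(\|\phi\|_2+t\|\nabla\phi\|_2\big),\qquad0<t\le1.
\end{equation}

Let $\varphi$ be a smooth mollifier supported in the unit ball of $\R^n$, and put $\chi^e(x,t)=\varphi_t*\chi_\xi(x)$. Each first derivative of $\chi^e$, including $\partial_t\chi^e$, is a convolution of $\nabla_x\chi_\xi$ with a smooth kernel at scale $t$. By \eqref{msp} and duality, $\|\nabla\chi^e(\cdot,t)\|_{L^2(\Delta(x_Q,1))}\le C\delta t^{-1/4}$, and this is square integrable in $t$. The function $\widetilde\chi=\chi_\xi-\chi^e$ has zero trace on $\{t=0\}$, and $\partial_t\widetilde\chi=-\partial_t\chi^e$. Therefore
$$
\|\widetilde\chi\|_{L^2(B^+)}+\|\nabla\widetilde\chi-(\Gamma-\xi)\|_{L^2(B^+)}\le C\delta.
$$
Let $\phi\in C^2(\overline{B^+})$ be real and vanish near $\partial B$. If $Z\in L^2(B^+;\V)$ is divergence free, testing it with $\phi\widetilde\chi\in W^{1,2}_0(B^+)$ gives
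\begin{equation}\label{divcurl}
\Big|\int_{B^+}\phi\,\langle Z,\Gamma-\xi\rangle\Big|\le C\delta\|\phi\|_{C^1}\|Z\|_2.
\end{equation}

Now let $v\in\Sol(B)$. Since $A^*\Gamma-\bar A\xi$ is divergence free and $\phi v\in W^{1,2}_0(B^+)$,
$$
\int_{B^+}\phi\,\langle(A-A_Q)\nabla v,\xi\rangle
=-\int_{B^+}\phi\,\langle A\nabla v,\Gamma-\xi\rangle-\int_{B^+}\langle v\otimes\nabla\phi,\ A^*\Gamma-\bar A\xi\rangle.
$$
Use \eqref{divcurl} for the first term. For the second, use \eqref{msp} with $t=1$ on each horizontal slice. Both are at most $C\delta\|\phi\|_{C^2}\|v\|_B$. Expanding $\Phi$ in a real basis of $\V$, we obtain \eqref{CH2}.

Finally, fix $0\le\phi\in C_c^\infty(B^+)$ with integral $1$. By \eqref{msp}, Jensen's inequality, and \eqref{divcurl} with $Z=A^*\Gamma$,
$$
\lambda-C\delta\le\lambda\Big|\int\phi\,\Gamma\Big|^2\le\Re\int\phi\,\langle A^*\Gamma,\Gamma\rangle\le\Re\langle\bar A\xi,\xi\rangle+C\delta.
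$$
Thus $A_Q$ is elliptic with constant $\lambda/2$ when $\delta$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A corona decomposition}\label{sec:corona}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{thm:corona}
If $A$ satisfies {\rm(CH)}, there are a Carleson family $\B\subset\D$ and a constant $C_1\ge1$ such that $\rho(Q,P)\le C_1$ whenever $Q\subset P$ and no $R\in\B$ satisfies $Q\subset R\subset P$.
\end{theorem}

In this section $\theta\le1/32$ is a negative power of $2$, to be chosen, and $\widehat Q$ is the ancestor of $Q$ of side $\ell(Q)/\theta$. Constants may depend on $M$. They depend on $\theta$ only when written $C_\theta$.

\subsection{Approximation by linear functions}
For $v\in\Sol(B_P)$ define the excess
$$
\E(v,P)=\inf_{c\in\C^N}[v-tc]_{B_P}\le C\|v\|_P.
$$
The conormal derivative of $v$ acts on real Lipschitz functions $\phi$ with compact support in the flat part of $B_P^+$ by
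$$
\partial_Av(\phi)=-\int_{B_P^+}(A\nabla v)\nabla U\in\C^N.
$$
Here $U$ is any Lipschitz extension of $\phi$ with compact support in $B_P$. Let $a_P$ be the $N\times N$ block of $A_P$ corresponding to the two $t$-derivatives. Then $|a_P|\le M$ and $|a_P^{-1}|\le M$.

\begin{lemma}\label{lem:step}
Let $Q\in\D$ and $v\in\Sol(B_{\widehat Q})$. There is $c\in\C^N$, with $|c|\le C\|v\|_{\widehat Q}$, such that for all $\phi$ adapted to $Q$,
\begin{equation}\label{step}
[v-tc]_{2B_Q}+\Big|\partial_Av(\phi)-a_{\widehat Q}\,c\int\phi\Big|
\le C\theta\,\E(v,\widehat Q)+C_\theta\,\eps_{\widehat Q}\|v\|_{\widehat Q}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $B=B_{\widehat Q}$ has radius $1$. Write $\bar A=A_{\widehat Q}$ and $e=\eps_{\widehat Q}\|v\|_B$, and note that $2B_Q\subset\frac18B$. Take $\eta\in C_c^\infty(B)$ with $\eta=1$ on $\frac12B$. Let $z$ be the finite energy function on $\R^{n+1}_+$ with zero trace such that
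$$
\int\langle\bar A\nabla z,\nabla U\rangle=\int\eta\,\langle(\bar A-A)\nabla v,\nabla U\rangle
$$
for all finite energy $U$ with zero trace. Given $\varphi\in C^m_c(B)$, take for $U$ the solution of $-\dv(\bar A^*\nabla U)=\varphi$. By regularity, $\|\eta\nabla U\|_{C^2}\le C\|\varphi\|_{C^m}$. Hence \eqref{CH2} gives $[z]_B\le Ce$.

The function $\bar v=v-z$ solves $\dv(\bar A\nabla\bar v)=0$ in $\frac12B^+$ and vanishes on $\{t=0\}$. So does $\bar v-tc_0$ for every $c_0\in\C^N$. By regularity and Lemma \ref{lem:weak} for $\bar A$,
$$
\sup_{\frac18B^+}|\nabla\bar v|\le C\|v\|_B,\qquad
\sup_{\frac18B^+}|\nabla^2\bar v|\le C\inf_{c_0}[\bar v-tc_0]_{\frac12B}\le C\,\E(v,\widehat Q)+Ce.
$$
Let $c=\partial_t\bar v(x_Q,0)$. Then $tc$ is the first order Taylor polynomial of $\bar v$ at $(x_Q,0)$. Since $[z]_{2B_Q}\le C_\theta e$, the bound for $[v-tc]_{2B_Q}$ follows.

Extend $\phi$ to $U\in C_c^{m+2}(B_Q)$ by means of a cut-off in $t$, and write
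$$
\partial_Av(\phi)=-\int_{B^+}(\bar A\nabla(tc))\nabla U-\int_{B^+}(\bar A\nabla(v-tc))\nabla U-\int_{B^+}((A-\bar A)\nabla v)\nabla U.
$$
The first term equals $a_{\widehat Q}\,c\int\phi$. After one integration by parts, the second is at most $C[v-tc]_{2B_Q}$. The third is at most $C_\theta e$ by \eqref{CH2}.
\end{proof}

Write $\Pi_k\partial_Av(x)=\partial_Av(\Pi_k(x,\cdot))$. For $\ell(Q)=2^{-k}$, define the mean flux
$$
\Psi_v(Q)=\Pi_k\partial_Av(x_Q).
$$
Lemma \ref{lem:weak} gives $\|v\|_Q\le C|c|+C[v-tc]_{2B_Q}$. Hence, by Lemma \ref{lem:step}, there is $C_0$ independent of $\theta$ such that
\begin{equation}\label{onestep}
\|v\|_Q\le C_0|\Psi_v(Q)|+C_0\theta\|v\|_{\widehat Q},\qquad|\Psi_v(Q)|\le C_0\|v\|_{\widehat Q},
\end{equation}
for all $v\in\Sol(B_{\widehat Q})$, provided $\eps_{\widehat Q}$ is small enough in terms of $\theta$.

\subsection{Proof of Theorem \ref{thm:corona}}
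We shall choose $\theta$ small, and then $\delta>0$ small in terms of $\theta$.

\smallskip
\emph{Step 1: model solutions.} For $P\in\D$, let $V$ be the $N\times N$ matrix function whose columns lie in $\Sol(B_P)$ and for which $V-tI\in W^{1,2}_0(B_P^+)$. Then $\|V\|_P\le C$. There is $\delta'\ge\delta$, tending to $0$ with $\delta$, such that
\begin{equation}\label{V-flat}
[V-tI]_{B_P}\le\delta'\qquad\text{whenever }\eps_P\le\delta.
\end{equation}
Indeed, take any sequence of rescaled examples with $\eps_P\to0$. Along a subsequence, $A_P$ converges to an elliptic matrix $\bar A$, and $V-tI$ converges weakly in $W^{1,2}_0$ and strongly in $L^2$. By \eqref{CH2} the limit solves the system with coefficients $\bar A$, so it is zero.

\smallskip
\emph{Step 2: the stopping time.} Let $\mathcal F(P)$ consist of the maximal dyadic cubes $Q\subset P$ for which at least one of the following holds:
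\begin{enumerate}
\item[$(i)$] $\sum_{Q\subset R\subset P}\eps_R^2>\delta^2$;
\item[$(ii)$] $\ell(Q)\le\theta\ell(P)$ and $|\Psi_V(Q)-a_P|>1/(2M)$.
\end{enumerate}
Let $\mathbf S=\mathbf S(P)$ consist of the dyadic subcubes of $P$ not contained in any cube of $\mathcal F(P)$. If $\eps_P>\delta$, then $\mathcal F(P)=\{P\}$ and $\mathbf S$ is empty. In Steps 2 to 4 we assume $\eps_P\le\delta$.

If $Q\in\mathbf S$ and $\ell(Q)\le\theta\ell(P)$, then \eqref{onestep} applies to $Q$, and both $\Psi_V(Q)$ and its inverse have norm at most $2M$. We claim that
\begin{equation}\label{V-bdd}
\|V\|_Q\le C_2,\qquad Q\in\mathbf S,
\end{equation}
with $C_2$ independent of $\theta$. This is clear if $\ell(Q)\ge\ell(P)/2$. If $\theta\ell(P)<\ell(Q)\le\ell(P)/4$, Lemma \ref{lem:weak} and \eqref{V-flat} give $\|V\|_Q\le C+C_\theta\delta'$. For smaller cubes the claim follows by induction from \eqref{onestep}, once $C_0\theta\le\frac12$.

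\smallskip
\emph{Step 3: the Lipschitz estimate in $\mathbf S$.} Let $Q\subset R$ both belong to $\mathbf S$, and let $v\in\Sol(B_R)$. Let $R=Q_0\supset Q_1\supset\dots\supset Q_I$ be all the cubes containing $Q$ with $\ell(Q_i)=\theta^i\ell(R)$. Put
$$
c_0=0,\qquad c_i=\Psi_V(Q_i)^{-1}\Psi_v(Q_i)\quad(i\ge1),\qquad v_i=v-Vc_i.
$$
Then $c_{i+1}-c_i=\Psi_V(Q_{i+1})^{-1}\Psi_{v_i}(Q_{i+1})$, so $|c_{i+1}-c_i|\le2MC_0\|v_i\|_{Q_i}$ by \eqref{onestep}. Since $\Psi_{v_{i+1}}(Q_{i+1})=0$, \eqref{onestep} and \eqref{V-bdd} also give
$$
\|v_{i+1}\|_{Q_{i+1}}\le C_0\theta\|v_{i+1}\|_{Q_i}\le C_0\theta(1+2MC_0C_2)\|v_i\|_{Q_i}\le\tfrac12\|v_i\|_{Q_i}
$$
for $\theta$ small. Thus $\|v\|_{Q_I}\le\|v_I\|_{Q_I}+C_2|c_I|\le C\|v\|_R$. By \eqref{submult}, $\rho(Q,R)\le C_\theta$.

\smallskip
\emph{Step 4: the cubes satisfying $(ii)$.} The failure of $(i)$ on $\mathbf S$ gives $\sum_{R\in\mathbf S}\eps_R^2|R|\le\delta^2|P|$. Write $\E_Q=\E(V,Q)$. By \eqref{V-flat}, $\E_Q\le C_\theta\delta'$ if $\ell(Q)>\theta\ell(P)$. For the other cubes of $\mathbf S$, \eqref{step} and \eqref{V-bdd} give $\E_Q^2\le\frac12\E_{\widehat Q}^2+C_\theta\eps_{\widehat Q}^2$ if $\theta$ is small. This fixes $\theta$. Multiply by $|Q|$, sum over finitely many generations, absorb the first term, and pass to the limit. We obtain
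\begin{equation}\label{excess-sum}
\sum_{R\in\mathbf S}(\E_R^2+\eps_R^2)|R|\le C_\theta\delta'^2|P|.
\end{equation}

Let $2^{-k_0}=\theta\ell(P)$. Let $\mathcal I$ be the set of wavelets $\psi$ for which there is $Q\in\mathbf S$, with $\ell(Q)\le2^{-k_0}$, such that $\psi$ has scale $\ell(Q)$ and its support meets $Q$. Since $\int\psi=0$, \eqref{step} gives $|\partial_AV(\psi)|\le C_\theta|Q|^{1/2}(\E_{\widehat Q}+\eps_{\widehat Q})$. By \eqref{excess-sum}, the function
$$
G=\sum_{\psi\in\mathcal I}\partial_AV(\psi)\,\psi\qquad\text{satisfies}\qquad\|G\|_2^2\le C_\theta\delta'^2|P|.
$$

Let $Q\in\mathcal F(P)$ satisfy $(ii)$, with $\ell(Q)=2^{-k}$. All its proper ancestors in $P$ belong to $\mathbf S$. Therefore \eqref{wavelet} gives
$$
\Psi_V(Q)=\Pi_{k_0}\partial_AV(x_Q)+\Pi_kG(x_Q).
$$
Apply Lemma \ref{lem:step} to the columns of $V$ and to the cube of side $2^{-k_0}$ containing $Q$. By \eqref{step} and \eqref{V-flat}, the resulting matrix $c$ satisfies $|c-I|\le C_\theta\delta'$, and hence $|\Pi_{k_0}\partial_AV(x_Q)-a_P|\le C_\theta\delta'$. For small $\delta$ we conclude that $|\Pi_kG(x_Q)|\ge1/(4M)$, so $\M G\ge1/C$ on $Q$. By the maximal theorem,
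$$
\sum_{Q\in\mathcal F(P),\ (ii)\text{ holds}}|Q|\le C\|G\|_2^2\le\tfrac12|P|
$$
if $\delta$ is small. This fixes $\delta$.

\smallskip
\emph{Step 5: packing.} Chebyshev's inequality for the cubes satisfying $(i)$, together with Step 4, shows that for every $P\in\D$,
\begin{equation}\label{pack}
\sum_{Q\in\mathcal F(P)}|Q|\le\tfrac12|P|+\delta^{-2}\sum_{R\in\mathbf S(P)\cup\mathcal F(P)}\eps_R^2|R|.
\end{equation}
Declare the $2^n$ dyadic cubes of side $2^j$ forming $[-2^j,2^j)^n$ to be \emph{tops}. Inductively, if $P$ is a top, declare the children of the cubes of $\mathcal F(P)$ to be tops. The families $\mathbf S(P)\cup\mathcal F(P)$, with $P$ a top, partition the dyadic subcubes of the initial tops. Let $\B_j$ be the union of the families $\mathcal F(P)$.

Fix $R_0$ inside an initial top and $r>0$. Let $\Sigma$ be the sum of $|Q|$ over the cubes $Q\in\B_j$ with $Q\subset R_0$ and $\ell(Q)\ge r$. Those that come from a top strictly containing $R_0$ are disjoint. Every top strictly inside $R_0$ is a child of a cube of $\B_j$ contained in $R_0$. Hence \eqref{pack} and \eqref{CH1} give
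$$
\Sigma\le|R_0|+\tfrac12(|R_0|+\Sigma)+\delta^{-2}M|R_0|.
$$
Thus the families $\B_j$ are Carleson, uniformly in $j$.

Suppose that $Q\subset R\subset[-2^j,2^j)^n$ and that no cube between $Q$ and $R$, these included, is in $\B_j$. Then $Q$ and $R$ lie in the same $\mathbf S(P)$, and Step 3 applies. Finally, pass to a subsequence along which $\mathbf 1_{\B_j}(Q)$ is eventually constant for every $Q\in\D$. The limit family $\B$ has both required properties. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the weights}\label{sec:weights}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a positive function $H$ on $\R^{n+1}_+$, write $H_Q=H(x_Q,\ell(Q))$. For a dyadic length $\ell$, put
$$
\mathcal T_\ell(x)=\sum_{2^{-j}\le\ell}\sup\big\{s|\nabla\log H(y,s)|:\ (y,s)\in W(x,t),\ 2^{-j-1}<t\le2^{-j}\big\}.
$$
The oscillation of $\log H$ on $\bigcup_{t\le\ell}W(x,t)$ is at most $C\mathcal T_\ell(x)$.

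\begin{proposition}\label{prop:weights}
Suppose that $A$ and $A^*$ satisfy {\rm(CH)}. There are $\gamma>0$, smooth positive functions $H$ and $K$ on $\R^{n+1}_+$, and $d\omega=w\,dx$ with $w\in A_1$, such that:
\begin{enumerate}
\item[$(i)$] $t|\nabla\log H|+t|\nabla\log K|\le C$, and $\omega(\Delta(x,t))\approx t^nH(x,t)K(x,t)$.
\item[$(ii)$] $\fint_P\mathcal T_{\ell(P)}\,dx+\fint_P\mathcal T_{\ell(P)}\,d\omega\le C$ for all $P\in\D$.
\item[$(iii)$] For all dyadic cubes $Q\subset P$,
$$
\rho(Q,P)\le C\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{\gamma-1}\frac{H_Q}{H_P},\qquad
\rho^*(Q,P)\le C\frac{K_Q}{K_P},\qquad
\Big(\frac{\ell(Q)}{\ell(P)}\Big)^{\frac12}\le C\frac{H_Q}{H_P}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\B$ be the union of the families given by Theorem \ref{thm:corona} for $A$ and $A^*$. Take $C_1$, and $\sigma$ from Lemma \ref{lem:envelope}, valid for both. Let $b$ be a large power of $2$, let $r_k=b^{-k}$, and let $\mathbb D_k$ be the dyadic cubes of side $r_k$. For $Q\in\mathbb D_k$, let $Q^\uparrow$ be its ancestor in $\mathbb D_{k-1}$. Call $Q$ \emph{bad} if $Q\subset R\subset Q^\uparrow$ for some $R\in\B$, and in that case set
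$$
\beta_Q=C_1\,b^{-\frac{1-\sigma}2}\max\{\rho(Q,Q^\uparrow),\rho^*(Q,Q^\uparrow)\}.
$$

\emph{Step 1: a small Carleson sequence.} We claim that for $P\in\mathbb D_k$, with $C$ independent of $b$,
\begin{equation}\label{beta}
\sum_{Q\subsetneq P,\ Q\text{ bad}}|Q|\le C|P|,\qquad
\sum_{Q\subsetneq P,\ Q\text{ bad}}\beta_Q^2|Q|\le Cb^{-\sigma}|P|.
\end{equation}
Assign to each bad $Q$ the largest $R\in\B$ with $Q\subset R\subset Q^\uparrow$. A given $R$ is assigned to cubes from at most two of the generations $\mathbb D_j$. Since $\B$ is Carleson, the first bound follows. By Theorem \ref{thm:corona} and \eqref{submult}, $\rho(Q,Q^\uparrow)\le C\rho(Q,R)$, and likewise for $\rho^*$. By Lemma \ref{lem:envelope}, the cubes to which $R$ is assigned contribute at most $Cb^{-1+\sigma}b^{1-2\sigma}|R|$ to the second sum. This proves \eqref{beta}.

For each bad $Q$, take a standard smooth bump with $\mathbf 1_Q\le\varphi_Q\le\mathbf 1_{3Q}$. Put
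$$
Y_k=1+\sum_{Q\in\mathbb D_k\text{ bad}}\beta_Q^2\varphi_Q,\qquad
\chi_k=1-\prod_{Q\in\mathbb D_k\text{ bad}}(1-\varphi_Q).
$$
Then $Y_k\le1+\sum_{Q\in\mathbb D_k}\alpha_Q\mathbf 1_Q$, where $\alpha_Q$ is the sum of $\beta_{Q'}^2$ over the bad $Q'\in\mathbb D_k$ contained in $3Q$. By \eqref{beta} we can fix $b$ so large that $\sum_{Q\subsetneq P}\alpha_Q|Q|\le\frac12|P|$ for all $k$ and all $P\in\mathbb D_k$. From now on, constants may depend on $b$.

Expand $\prod_{Q\subsetneq P}(1+\alpha_Q\mathbf 1_Q)$ as a sum over strictly decreasing chains of cubes. The chains of length $i$ contribute at most $2^{-i}$ to its mean on $P$. Hence
\begin{equation}\label{khas}
\fint_P\prod_{j>k}Y_j\,dx\le2,\qquad P\in\mathbb D_k.
\end{equation}

\emph{Step 2: definition of $H$, $K$ and $w$.} Fix a smooth non-increasing function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\phi_k^\pm=\frac12(\log Y_k\pm\chi_k\log b)$. By \eqref{submult}, $\beta_Q\le C$, so $|\nabla^j\phi_k^\pm|\le C_jr_k^{-j}$ for all $j\ge0$. Define
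$$
\log H(x,t)=\sum_{k\in\mathbb Z}\big(\zeta(t/r_k)\phi_k^-(x)-\mathbf 1_{k\le0}\,\phi_k^-(0)\big),
$$
and define $K$ in the same way with $\phi_k^+$. The series and their derivatives converge locally uniformly. For $i<j$,
\begin{equation}\label{ratios}
\frac{H(x,r_j)}{H(x,r_i)}=\prod_{i<k\le j}\big(b^{-\chi_k(x)}Y_k(x)\big)^{\frac12},\qquad
\frac{K(x,r_j)}{K(x,r_i)}=\prod_{i<k\le j}\big(b^{\chi_k(x)}Y_k(x)\big)^{\frac12}.
\end{equation}
Let $\Omega_k$ be the union of the cubes $(3+32\sqrt n)Q$ with $Q\in\mathbb D_k$ bad. Differentiating the series, we find that for $(y,s)\in W(x,t)$,
\begin{equation}\label{gradH}
s|\nabla\log H(y,s)|+s|\nabla\log K(y,s)|\le C\sum_{r_k\ge t/8}\frac t{r_k}\mathbf 1_{\Omega_k}(x)\le C.
\end{equation}

The product $HK$ increases, as $t\to0$, to a function $w$, and $w=(HK)(\cdot,r_k)\prod_{j>k}Y_j$ for every $k$. By \eqref{khas} and \eqref{gradH},
$$
(HK)(x,t)\le C\operatorname*{ess\,inf}_{\Delta(x,t)}w,\qquad\fint_{\Delta(x,t)}w\le C(HK)(x,t).
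$$
Thus $w\in A_1$ and $(i)$ holds.

By \eqref{gradH}, $\mathcal T_\ell\le C+C\sum_{r_k\le\ell}\mathbf 1_{\Omega_k}$. The bad cubes form a Carleson family by \eqref{beta}. They also satisfy the packing condition for $\omega$. Indeed, $\omega(Q)\le C|Q|\operatorname*{ess\,inf}_Qw$, and integrating over the level sets of $w$ gives $\sum_{Q\subset P,\,Q\text{ bad}}|Q|\operatorname*{ess\,inf}_Qw\le C\omega(P)$. Since both measures are doubling, $(ii)$ follows.

\smallskip
\emph{Step 3: proof of $(iii)$.} By \eqref{submult} and \eqref{gradH}, we may assume that $P\in\mathbb D_i$ and $Q\in\mathbb D_j$ with $i<j$. Let $x=x_Q$, and let $Q_k\in\mathbb D_k$ contain $x$. Theorem \ref{thm:corona} applies across every run of consecutive indices $k$ for which $Q_k$ is not bad. The number of maximal runs exceeds the number of bad indices by at most one. Hence
$$
\max\{\rho(Q,P),\rho^*(Q,P)\}\le C_1\prod_{i<k\le j,\ Q_k\text{ bad}}b^{\frac{1-\sigma}2}\beta_{Q_k}
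\le C_1\prod_{i<k\le j}\big(b^{(1-\sigma)\chi_k(x)}Y_k(x)\big)^{\frac12}.
$$
Since $0\le\chi_k\le1$, we have $(1-\sigma)\chi_k\le\chi_k$ and $(1-\sigma)\chi_k\le2-\sigma-\chi_k$. Comparing with \eqref{ratios} gives the first two inequalities, with $\gamma=\sigma/2$. The third follows from \eqref{ratios} because $Y_k\ge1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}\label{sec:proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By Proposition \ref{prop:CH}, we may take $\gamma,H,K,\omega$ as in Proposition \ref{prop:weights}. Properties $(i)$ and $(ii)$ imply \eqref{H-carl}. They also show that $\mathcal T_\ell(x)\to0$ as $\ell\to0$, for a.e.~$x$. At such points $H$ converges, uniformly on the regions $W(x,t)$, to a limit $h(x)\in(0,\infty)$. Finally, $|\log h-\log H_P|\le C\mathcal T_{\ell(P)}$ on $P$, so $(i)$ and $(ii)$ give $\log h\in\mathrm{BMO}$.

\subsection{Off-diagonal estimates for the Green operator}
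Let $\dot W$ be the completion of $C_c^\infty(\R^{n+1}_+;\C^N)$ for the norm $\|\nabla u\|_2$, and put $Du=(u/t,\nabla u)$. By Hardy's inequality, $\|Du\|_2\approx\|\nabla u\|_2$ on $\dot W$. For $F\in L^2(\R^{n+1}_+;\C^N\times\V)$, let $\G F\in\dot W$ be the solution of
\begin{equation}\label{green}
\int\langle A\nabla\G F,\nabla\phi\rangle=\int\langle F,D\phi\rangle,\qquad\phi\in\dot W.
\end{equation}
Define $\G_*$ in the same way with $A^*$. Then $D\G$ is bounded on $L^2$, and its adjoint is $D\G_*$. For dyadic cubes $Q,R$ set $d=\ell(Q)+\ell(R)+|x_Q-x_R|$ and
$$
F_R=\Big(\fint_{W_R}\Big|\frac{tF}{H}\Big|^2\Big)^{\frac12},\qquad
\K(Q,R)=\Big(\frac{\ell(Q)}d\Big)^\gamma\frac1{\omega(\Delta(x_Q,d))}.
$$
Note that $(Du)_Q$ controls the averages of $u/H$ and $t\nabla u/H$ on $W_Q$.

\begin{proposition}\label{prop:green}
If $F\in L^2$ is supported in $W_R$, then $(D\G F)_Q\le C\,\K(Q,R)\,F_R\,\omega(R)$ for every $Q\in\D$.
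\end{proposition}

\begin{proof}
Let $s$ be the largest dyadic length not exceeding $c_0d$, where $c_0$ is a small dimensional constant. Call $Q$ \emph{small} if $\ell(Q)\le s$. If so, let $O_Q=B_{Q'}^+$, where $Q'$ is its ancestor of side $s$. Otherwise let $O_Q=W_Q$. Define $O_R$ likewise. If one of the two cubes is small, then $O_Q$ and $O_R$ are disjoint, since a common point would force $d\le Cc_0d$. Put $X=(x_Q,d)$ and
$$
\alpha=\Big(\frac{|W_Q|}{d^{n+1}}\Big)^{\frac12}\Big(\frac{\ell(Q)}d\Big)^{\gamma-1}\frac{H_Q}{H(X)},\qquad
\alpha_*=\Big(\frac{|W_R|}{d^{n+1}}\Big)^{\frac12}\frac{K_R}{K(X)}.
$$
If $Q$ is small, then $\G F\in\Sol(B_{Q'})$. Poincar\'e's inequality and Proposition \ref{prop:weights} give
$$
\|D\G F\|_{L^2(W_Q)}\le C\alpha\|D\G F\|_{L^2(O_Q)}.
$$
If $Q$ is not small, this is trivial because $\alpha\approx1$. In the same way, for $F'$ supported in $O_Q$,
$$
\|D\G_*F'\|_{L^2(W_R)}\le C\alpha_*\|D\G_*F'\|_{L^2(O_R)}\le C\alpha_*\|F'\|_2.
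$$
By duality, $\|D\G F\|_{L^2(W_Q)}\le C\alpha\alpha_*\|F\|_2$. In terms of averages, this reads
$$
(D\G F)_Q\le C\Big(\frac{\ell(Q)}d\Big)^\gamma\frac{H_RK_R|R|}{H(X)K(X)d^n}\,F_R.
$$
Proposition \ref{prop:weights}$(i)$ completes the proof.
\end{proof}

Let $\mathcal AF=\sum_RF_R\mathbf 1_R$, a dyadic conical functional. If $\mathcal AF\in L^1(\omega)$, then the series $\G F:=\sum_R\G(F\mathbf 1_{W_R})$ converges absolutely in $W^{1,2}_{\rm loc}$. It satisfies \eqref{green} for compactly supported $\phi$, and it agrees with the previous definition if also $F\in L^2$. By doubling,
\begin{equation}\label{green-est}
(D\G F)_Q\le C\sum_R\K(Q,R)F_R\,\omega(R)\le C\int\K_{\ell(Q)}(x_Q,y)\,\mathcal AF(y)\,d\omega(y).
\end{equation}
Each $W(x,t)$ is covered by boundedly many boxes $W_Q$ with $\ell(Q)\approx t$ and $|x_Q-x|\le Ct$. Summing over annuli gives $\int\K_t(x,y)|g(y)|\,d\omega(y)\le C\M_\omega g(x)$. Therefore
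\begin{equation}\label{green-NT}
\NT(\G F/H)\le C\M_\omega(\mathcal AF).
\end{equation}
Moreover, $\G F/H$ has boundary value $0$. For a single term of the series this holds because $\K(Q,R)\to0$ as $Q$ shrinks to a point. The general case follows from \eqref{green-NT} and the weak type $(1,1)$ of $\M_\omega$.

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mathcal X=L^1(\K_1(0,y)\,d\omega(y))$. Any two kernels $\K_t(x,\cdot)$ are comparable, with locally uniform constants. Hence $\M_\omega g\not\equiv\infty$ implies $g\in\mathcal X$.

\subsubsection{Proof of Theorem \ref{thm:main}, part $(a)$}
Write $f=hg$ and assume first that $g\in C_c^\infty$. For dyadic $s\le1$, and $\zeta$ as in Section \ref{sec:weights}, put
$$
U_s(x,t)=H(x,t)\,g(x)\,\zeta(t/s),\qquad F^s=(0,-A\nabla U_s).
$$
Let $\tau_R=\ell(R)+\sup_{W_R}t|\nabla\log H|$ if $R$ meets $\supp g$ and $\ell(R)\le2$, and let $\tau_R=0$ otherwise. By Proposition \ref{prop:weights}$(ii)$,
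\begin{equation}\label{tau}
\sum_R\tau_R\,\omega(R)<\infty.
\end{equation}
The product rule gives, with $C$ independent of $g$,
\begin{equation}\label{Fs}
F^s_R\le C\,\mathbf 1_{\ell(R)=2s}\sup_R|g|+C_g\,\mathbf 1_{\ell(R)\le2s}\,\tau_R.
\end{equation}
Thus $\mathcal AF^s\in L^1(\omega)$, and $u_f=U_s+\G F^s$ is a solution. It does not depend on $s$: the difference $U_s-U_{s'}$ belongs to $C_c^\infty(\R^{n+1}_+)$, so $\G(F^s-F^{s'})=U_{s'}-U_s$. Since $\G F^s/H$ has boundary value $0$, the function $u_f/H$ has boundary value $g$.

Fix $Q$ and let $s\to0$. Eventually $U_s=0$ on $W_Q$. Insert \eqref{Fs} into \eqref{green-est}. The contribution of the numbers $\tau_R$ tends to $0$ by \eqref{tau}. Since $g$ is continuous, we obtain
\begin{equation}\label{poisson}
(Du_f)_Q\le C\int\K_{\ell(Q)}(x_Q,y)\,|g(y)|\,d\omega(y).
\end{equation}

The space $C_c^\infty$ is dense in $\mathcal X$. By \eqref{poisson}, the map $g\mapsto u_{hg}$ extends to a continuous linear map from $\mathcal X$ into the solutions in $W^{1,2}_{\rm loc}$, and \eqref{poisson} persists. This gives \eqref{main-est}.

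It remains to identify the boundary value when $g\in\mathcal X$. Fix a ball $\Delta$. Write $g=g_1+g_2+g_3$, where $g_1\in C_c^\infty$, the norm $\|g_2\|_{L^1(\omega)}$ is as small as we wish, and $g_3$ vanishes on $2\Delta$. For $x\in\Delta$, \eqref{main-est} shows that the average of $u_{hg_3}/H$ on $W(x,t)$ is $O(t^\gamma)$. Hence
$$
\limsup_{t\to0}\Big(\fint_{W(x,t)}\Big|\frac{u_f}H-g(x)\Big|^2\Big)^{\frac12}\le C\M_\omega g_2(x)\qquad\text{for a.e. }x\in\Delta.
$$
By the weak type $(1,1)$ of $\M_\omega$, the left side vanishes almost everywhere. Since $H\to h$, the solution $u_f$ has boundary value $f$. \qed

\subsubsection{Proof of Theorem \ref{thm:main}, part $(b)$}
Let $\mathcal N=\NT(u/H)$, which belongs to $\mathcal X$. For $s$ dyadic and small and $S$ large, let $\eta(x,t)=(1-\zeta(t/s))\,\zeta(|(x,t)|/S)$. Then $\eta u\in\dot W$, and the equation for $u$ shows that $\eta u=\G F$ with
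$$
F=\big(-t(A\nabla u)\nabla\eta,\ A(u\otimes\nabla\eta)\big).
$$
By Caccioppoli's inequality, for every $y\in R$,
$$
F_R\le C\sup_{W_R}(t|\nabla\eta|)\,\Big(\fint_{W(y,\ell(R))}\Big|\frac uH\Big|^2\Big)^{\frac12}.
$$
Fix $Q$ and apply \eqref{green-est}. The derivative of the first factor of $\eta$ lives on the boxes with $\ell(R)=2s$. The derivative of the second is $O(1/S)$, and it lives on boxes for which $\ell(R)\le4S$ and $d\approx S$. Therefore, once $\eta=1$ on $W_Q$,
$$
(Du)_Q\le C\int\K_{\ell(Q)}(x_Q,y)\Big(\fint_{W(y,2s)}\Big|\frac uH\Big|^2\Big)^{\frac12}d\omega(y)
+C\Big(\frac{\ell(Q)}S\Big)^\gamma\fint_{\Delta(0,CS)}\mathcal N\,d\omega.
$$
Both integrands are bounded by $C_Q\K_1(0,y)\mathcal N(y)$, and they tend to $0$ almost everywhere as $s\to0$ and $S\to\infty$. By dominated convergence, $u=0$ on $W_Q$. \qed

\subsubsection{Proof of Theorem \ref{thm:main}, part $(c)$}
We keep the notation of part $(a)$. Let $\widetilde U_s(x,t)=U_s(x,\max\{t,s\})$ and $\widetilde F^s=(0,-A\nabla\widetilde U_s)$. The Lax--Milgram solution with data $H(\cdot,s)g$ is $\widetilde U_s+\G\widetilde F^s$. On $\{t>s\}$ it differs from $u_{hg}$ by $\G(\widetilde F^s-F^s)$, and $\widetilde F^s=F^s$ there.

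Suppose $\ell(R)\le s$, and let $R'$ be the ancestor of $R$ of side $s$. By the last inequality in Proposition \ref{prop:weights}$(iii)$,
$$
\widetilde F^s_R\le C_g\,\frac{\ell(R)}s\,\frac{H_{R'}}{H_R}\,\tau_{R'}\le C_g\Big(\frac{\ell(R)}s\Big)^{\frac12}\tau_{R'}.
$$
With \eqref{Fs}, this gives $\|\mathcal A(\widetilde F^s-F^s)\|_{L^1(\omega)}\le C_g\sum_{\ell(R)\le s}\tau_R\,\omega(R)$. The right side tends to $0$ by \eqref{tau}, and \eqref{green-est} finishes the proof. \qed

\subsection{Proof of Corollary \ref{cor:big}}
Let
$$
E=\Big\{x\in P:\ \mathcal T_{\ell(P)}(x)\le\frac C\eta,\quad w(x)\le\frac2\eta\fint_Pw\Big\}.
$$
By Proposition \ref{prop:weights}$(ii)$ and Chebyshev's inequality, $|E|\ge(1-\eta)|P|$ if $C$ is large. Let $x,y\in E$ and $t\le\ell(P)$. Then $h(y)\approx H_P$, and $H\approx H_P$ on $W(x,t)$, with constants depending on $\eta$. Since $w\in A_1$,
$$
\K_t(x,y)\,w(y)\le C_\eta\frac{t^\gamma}{(t+|x-y|)^{n+\gamma}}.
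$$
In particular $f/h\in L^1(\omega)$, and the result follows from \eqref{main-est}. \qed

\begin{remark}
The proofs show that Theorem \ref{thm:main} and its corollaries hold whenever $A$ and $A^*$ satisfy (CH). The pair $(H,\omega)$ is not unique, and \eqref{main-est} is an upper bound rather than a representation formula. We have not addressed the Neumann and regularity problems, nor conical square function estimates with respect to $\omega$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Grundlehren Math. Wiss. \textbf{352}, Springer, 2019.

\bibitem{ArM} S. Armstrong, J.-C. Mourrat, \emph{Lipschitz regularity for elliptic equations with random coefficients}, Arch. Ration. Mech. Anal. \textbf{219} (2016).

\bibitem{Auscher} P. Auscher, \emph{On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\R^n$ and related estimates}, Mem. Amer. Math. Soc. \textbf{186} (2007), no. 871.

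\bibitem{AAM} P. Auscher, A. Axelsson, A. McIntosh, \emph{Solvability of elliptic systems with square integrable boundary data}, Ark. Mat. \textbf{48} (2010).

\bibitem{AE} P. Auscher, M. Egert, \emph{Boundary value problems and Hardy spaces for elliptic systems with block structure}, Progr. Math. \textbf{346}, Birkh\"auser, 2023.

\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. (2) \textbf{156} (2002).

\bibitem{AM} P. Auscher, J.M. Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part III}, J. Funct. Anal. \textbf{241} (2006).

\bibitem{AL} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem{BS} H. Boas, E. Straube, \emph{Integral inequalities of Hardy and Poincar\'e type}, Proc. Amer. Math. Soc. \textbf{103} (1988).

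\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem{CG} A. Cherkaev, L. Gibiansky, \emph{Variational principles for complex conductivity, viscoelasticity, and similar problems in media with complex moduli}, J. Math. Phys. \textbf{35} (1994).

\bibitem{CGO} J. Conlon, A. Giunti, F. Otto, \emph{Green's function for elliptic systems: existence and Delmotte--Deuschel bounds}, Calc. Var. Partial Differential Equations \textbf{56} (2017).

\bibitem{DK} B. Dahlberg, C. Kenig, \emph{$L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains}, in Analysis and partial differential equations, Dekker, 1990.

\bibitem{Dau} I. Daubechies, \emph{Ten lectures on wavelets}, SIAM, 1992.

\bibitem{DGMQ} G. David, A. Gloria, S. Mayboroda, S. Qi, \emph{Periodic homogenization and harmonic measures}, arXiv:2504.17396.

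\bibitem{DLM} G. David, L. Li, S. Mayboroda, \emph{Carleson measure estimates for the Green function}, Arch. Ration. Mech. Anal. \textbf{243} (2022).

\bibitem{DS} G. David, S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque \textbf{193} (1991).

\bibitem{DHM} M. Dindo\v s, S. Hwang, M. Mitrea, \emph{The $L^p$ Dirichlet boundary problem for second order elliptic systems with rough coefficients}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem{DP} M. Dindo\v s, J. Pipher, \emph{Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem}, Adv. Math. \textbf{341} (2019).

\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GM} M. Giaquinta, L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, second edition, Edizioni della Normale, 2012.

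\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. \textbf{88} (2020).

\bibitem{HKMP1} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{HKMP2} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. \textbf{361} (2015).

\bibitem{JK} D. Jerison, C. Kenig, \emph{The Dirichlet problem in non-smooth domains}, Ann. of Math. (2) \textbf{113} (1981).

\bibitem{KKPT} C. Kenig, H. Koch, J. Pipher, T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. \textbf{153} (2000).

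\bibitem{KP} C. Kenig, J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. \textbf{45} (2001).

\bibitem{MP} J.M. Martell, C. Prisuelos-Arribas, \emph{Weighted Hardy spaces associated with elliptic operators. Part I: Weighted norm inequalities for conical square functions}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{May} S. Mayboroda, \emph{The connections between Dirichlet, regularity and Neumann problems for second order elliptic operators with complex bounded measurable coefficients}, Adv. Math. \textbf{225} (2010).

\bibitem{MS} P. Milman, Yu. Semenov, \emph{Global heat kernel bounds via desingularizing weights}, J. Funct. Anal. \textbf{212} (2004).

\bibitem{MT} F. Murat, L. Tartar, \emph{$H$-convergence}, in Topics in the mathematical modelling of composite materials, Birkh\"auser, 1997.

\end{thebibliography}
\end{document}
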